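# Dynamic Steiner Forest with Polylogarithmic Recourse: the Optimal Deterministic Ratio Is Θ((log log n)²)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Can one maintain a constant-competitive Steiner forest while changing only a few edges per update? We show that one cannot, even on the line and even with randomization. For deterministic algorithms we find the tight trade-off. With at most $n$ demand pairs and $R$ edge changes per update, where $\log^5 n\le R\le\sqrt n$, the optimal competitive ratio is $\Theta(\log^2(\log n/\log R))$. The upper bound is a polynomial-time, fully dynamic algorithm with worst-case recourse. The lower bound holds for amortized recourse with deletions, and for worst-case recourse without deletions.

## 1. Introduction

Let $(X,d)$ be a finite metric space. An *edge* is a pair of points, and $d(F)$ is the total length of an edge set $F$. The demand set $D_t$ starts empty, and each update inserts or deletes one pair. A bound $n$ on $|D_t|$ is known.

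After update $t$, the algorithm outputs an edge set $F_t$ that connects every pair in $D_t$. It is *$\rho$-competitive* if always $d(F_t)\le\rho\,\mathrm{OPT}(D_t)$. It has *worst-case recourse* $R$ if always $|F_t\triangle F_{t-1}|\le R$, and *amortized recourse* $R$ if the first $t$ updates cause at most $Rt$ changes. For randomized algorithms, these bounds are required in expectation on each fixed sequence.

### Previous work

The special case of Steiner *tree* was introduced by Imase and Waxman [12]. A constant ratio is possible with constant recourse. Under insertions this is due to Megow et al. [14] (amortized) and Gu, Gupta and Kumar [9] (worst-case). Under insertions and deletions it is due to Gupta and Kumar [10] (amortized).

The extension to Steiner *forest* was posed in [10] and by Groß et al. [8]. The latter ask to "maintain a constant-approximate Steiner Forest while changing the solution by only a few edges in each update". They also describe the extension of the arrival and departure model to forests as wide open.

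Berman and Coulston [5] obtain ratio $O(\log n)$ under insertions, without removing edges. The best result with recourse is by Long, Mahabadi, Sarkar and Tarnawski [13]: ratio $O(1)$ with $O(\log n)$ *amortized* recourse, under *insertions only*. For worst-case recourse, or with deletions, I know of no earlier low-recourse algorithm with ratio $o(\log n)$, and of no superconstant lower bound.

### Results

**Theorem 1.** For every integer $L\ge2$ there is a deterministic fully dynamic algorithm with competitive ratio $O(\log^2L)$, worst-case recourse $O(L^4n^{1/L})$ and polynomial update time.

**Theorem 2.** Let $R\ge2$ be an integer, let $n\ge R^2$, and put $q=\log n/\log R$. Consider an algorithm that has either

- worst-case recourse $R$ under insertions only, or
- amortized recourse $R$ under insertions and deletions.

Its competitive ratio on the line is $\Omega(\log^2q)$ if it is deterministic, and $\Omega(\log q)$ if it is randomized.

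**Corollary 3.** For large $n$ and $\log^5n\le R\le\sqrt n$, the optimal deterministic ratio is $\Theta(\log^2q)$. This holds in both models of Theorem 2 and in the fully dynamic worst-case model. In particular, it is $\Theta((\log\log n)^2)$ for $R=\log^cn$ with constant $c\ge5$.

*Proof.* Take $L=\lceil10q\rceil$ in Theorem 1. The recourse is $O(\log^4n\cdot R^{1/10})=O(R^{9/10})$. Theorem 2 gives the lower bound. ∎

The theorems also show that a large constant ratio $\rho$ needs, and is achieved deterministically with, recourse $n^{2^{-\Theta(\sqrt\rho)}}$. So the result of [13] can be neither deamortized nor extended to deletions.

Our algorithm uses only current and former terminals as vertices, as in [10, 12]. The lower bound allows arbitrary Steiner points.

### Ideas and credit

Bampis, Escoffier and Kononov [2] round a time-varying fractional solution with two thresholds. One threshold enforces feasibility, the other bounds the cost, and the gap between them pays for switching.

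Our algorithm has a loosely similar gap for the *deficiency* of a partial solution, the number of edges it still lacks. Deficiency moves by at most one per update, so a gap of order $\tau$ keeps a decision valid for $\tau$ updates. We use $L$ layers with geometrically decreasing gaps; a similar layering is used for clustering in [6]. Each layer rounds to one of its two thresholds. This choice makes all layers together cost $O(\mathrm{OPT})$, rather than $O(L\cdot\mathrm{OPT})$.

The layers work in contracted metrics. We convert their edges into few real edges using a variant of prize-collecting clustering [4], arranged as a Fenwick tree [7]. Lemma 5 uses edge classes like those of [8] and a shrinking reference solution as in [11]. Rebuilding is spread over time as in [16].

The lower bound draws on Meyerson's parking permit adversary [15] and on the critical branching behind random Kakeya constructions [3].

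## 2. The algorithm

Let $\mathrm{rk}(H)$ be the size of a spanning forest of $H$. Define the deficiency
$$\mathrm{def}(D\mid H)=\mathrm{rk}(D\cup H)-\mathrm{rk}(H).$$
It is the least number of edges that must be added to $H$ to connect every pair of $D$, and these edges can be taken from $D$. It changes by at most one when $D$ or $H$ changes by one element. Put
$$f(j;D\mid H)=\min\{d(S):\mathrm{def}(D\mid H\cup S)\le j\}.$$
For a pseudometric $\delta$, let $\delta/H$ be the shortest-path pseudometric obtained by giving the edges of $H$ length zero.

We use one published result. For nonnegative edge lengths, a 2-approximate Steiner forest can be found in polynomial time [1].

### 2.1 Three static lemmas

**Lemma 4 (partial solutions).** Given $D$, edge sets $E,H$ and an integer $j\ge1$, one can find in polynomial time a set $E'$ of edges between terminals of $D$ with
$$|E'|\le2\,\mathrm{def}(D\mid E),\qquad \mathrm{def}(D\mid E\cup E')\le8j,\qquad (d/H)(E')\le12f(j;D\mid H).$$

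*Proof.* Write $f=f(j;D\mid H)$. Choose $B\subseteq D$ of size $\mathrm{def}(D\mid E)$ such that $E\cup B$ connects $D$.

In the pseudometric $\min(d/H,\lambda)$, the pairs of $B$ can be connected at cost $f+j\lambda$. Shortcutting to the endpoints of $B$ loses a factor of 2. So [1] finds a forest on these endpoints that connects $B$ and costs at most $4(f+j\lambda)$. Delete its edges of $(d/H)$-length at least $\lambda$.

If $f/j\le\lambda\le2f/j$, at most $8j$ edges are deleted and the rest cost at most $12f$. If $f=0$, the same holds for all small $\lambda$.

Try all powers of two for $\lambda$, and return the cheapest result with at most $8j$ deletions. Polynomially many trials suffice: below the least positive distance the instance only scales, and above the largest distance it does not change. ∎

**Lemma 5 (exchange).** Let $H\subseteq H'$ and $\mathrm{def}(D\mid H')\le r$, with $r$ an integer. Let $Q$ be an edge set with weights $w\ge0$ such that $H\cup Q$ connects $D$. Then there are $Q',S\subseteq Q$ such that $H'\cup Q'$ connects $D$ and
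$$\mathrm{def}(D\mid H\cup S)\le3r,\qquad w(S)\le3\,w(Q\setminus Q').$$

*Proof.* Contract $H$. We may assume that $Q$ is inclusion-minimal, hence a forest. Identify each edge with its incidence vector over $\mathbb F_2$, and let $U=\mathrm{span}\,D\subseteq\mathrm{span}\,Q$. For any edge set $Y$, the codimension of $U\cap\mathrm{span}\,Y$ in $U$ is $\mathrm{def}(D\mid Y)$.

For $e\in Q$, let $a_e:U\to\mathbb F_2$ give the coefficient of $e$ in the basis $Q$. By minimality, $a_e\ne0$. Group edges with equal functionals into classes. Let the classes have total weights $w_1\ge\dots\ge w_m$ and functionals $a_1,\dots,a_m$.

*Claim: any $k$ of the $a_i$ have rank at least $k/3$.* Let $Z$ contain one edge from each of the $k$ classes. Contracting $D\cup(Q\setminus Z)$ turns $Z$ into a multigraph $\Gamma$. The rank of the $k$ functionals is
$$\mathrm{def}(D\mid Q\setminus Z)=k-\mathrm{rk}(\Gamma).$$
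The $Q$-path of each demand crosses the boundary of each vertex of $\Gamma$ an even number of times. So the functionals of the non-loop edges at a vertex sum to zero. They are distinct and nonzero, so there are either none or at least three. Hence $\mathrm{rk}(\Gamma)\le2k/3$, which proves the claim.

The subspace $U'=U\cap\mathrm{span}\,H'$ has codimension at most $r$. So the restrictions of $a_1,\dots,a_k$ to $U'$ have rank at least $k/3-r$. Scan the classes in order, and pick a class if its restriction is independent of those already picked.

Whenever $3r+3h-2\le m$, at least $h$ of the first $3r+3h-2$ classes are picked. The picked classes therefore weigh at least
$$w_{3r+1}+w_{3r+4}+\cdots\ \ge\ \tfrac13\sum_{i>3r}w_i.$$
Let $S$ be the union of the classes with $i>3r$, and let $Q'$ be $Q$ minus the picked classes. Both stated inequalities follow.

Finally, let $u\in U$. By independence, some $v\in U'$ agrees with $u$ on every picked functional. Then $u+v\in\mathrm{span}\,Q'$, so $u\in\mathrm{span}(H'\cup Q')$. ∎

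**Lemma 6 (lifting).** Given a pseudometric $\delta$, an edge set $H$ and $\theta\ge1$, there is a polynomial-time map $\mathrm{Lift}$ on multisets of edges, with $\mathrm{Lift}(\emptyset)=\emptyset$, such that:

1. $\mathrm{Lift}(G)$ connects the endpoints of every edge of $G$.
2. $\delta(\mathrm{Lift}(G))\le(1+1/\theta)\,(\delta/H)(G)+2(\theta+1)\,\delta(H)$.
3. Inserting or deleting one edge of $G$ changes at most 8 edges of $\mathrm{Lift}(G)$.

*Proof.* For a component $C$ of $H$, let $w(C)$ be its total $\delta$-length, which bounds its diameter. A *route* is a sequence $C_1,\dots,C_m$ of distinct components. Its length is $\sum_{i<m}\delta(C_i,C_{i+1})$. Fix a shortest route between every two components. Let $\mathcal R$ consist of all single components and all contiguous parts of the fixed routes, in both directions.

We group the components into *hubs*, one hub at a time. Start a hub with any unassigned component. Suppose a route $C_1,\dots,C_m$ in $\mathcal R$, with $m\ge2$, satisfies the following:

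- $C_m$ is in the hub and the other components are unassigned;
- its length is at most $\theta\sum_{i<m}w(C_i)$.

Then add its components to the hub. The hub is finished when no such route remains.

The hubs are spanned by connected graphs of total length at most $(\theta+1)\delta(H)$. By doubling and shortcutting, order the points of each hub along a path. These paths have total length at most $2(\theta+1)\delta(H)$.

Consider an edge $xy$ with $(\delta/H)(x,y)<\delta(x,y)$. For some route in $\mathcal R$,
$$(\delta/H)(x,y)=\delta(x,C_1)+\mathrm{len}(C_1,\dots,C_m)+\delta(C_m,y).$$
Take the earliest-built hub that meets this route. Let $C_i$ and $C_j$ be the first and last components of the route in that hub.

When the hub was finished, $C_1,\dots,C_{i-1}$ were unassigned. Hence $\theta\sum_{k<i}w(C_k)\le\mathrm{len}(C_1,\dots,C_i)$, and so
$$\delta(x,C_i)\le\delta(x,C_1)+(1+1/\theta)\,\mathrm{len}(C_1,\dots,C_i).$$
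The same holds at the other end. We can therefore fix points $a,b$ in this hub, depending only on $xy$, with
$$\delta(x,a)+\delta(b,y)\le(1+1/\theta)(\delta/H)(x,y).$$

To form $\mathrm{Lift}(G)$, replace each such edge $xy$ by $xa$ and $by$, and mark $a$ and $b$. Keep all other edges. In each hub, join consecutive marked points. Properties 1 and 2 follow. Marking or unmarking a point changes at most three edges, which gives property 3. ∎

### 2.2 Two-threshold layers

Let $M=\max(1000,\lceil n^{1/L}\rceil)$ and $\tau_s=M^{L-s}$. Put $D_t=\emptyset$ for $t\le0$.

For $1\le s\le L$, a *node of depth $s$* is a time interval $\nu=[i\tau_s,(i+1)\tau_s)$ with $i\in\mathbb Z$. Under inclusion the nodes form a tree, whose root has depth 0 and contains all times.

The node $\nu$ is *present* during $[(i-1)\tau_s,(i+2)\tau_s)$, and the root is always present. Three nodes of each positive depth are present at any time. The parent of a present node is present.

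When $\nu$ becomes present, it takes the snapshot $D_\nu=D_{(i-1)\tau_s}$ and computes two edge sets $E_\nu$ and $H_\nu$, which never change. Both are empty at the root. Let $E_{\le\nu}$ and $H_{\le\nu}$ be their unions over $\nu$ and its ancestors, and let $d_\nu=d/H_{\le\nu}$.

> **Two-threshold rule.** Let $\nu$ have depth $s$ and parent $\pi$. Apply Lemma 4 to $(D_\nu,E_{\le\pi},H_{\le\pi})$ twice. The threshold $j=4\tau_s$ gives the *fine* solution, and $j=110\tau_s$ gives the *coarse* solution. Let $E_\nu$ be the fine solution if its $d_\pi$-cost is at most 48 times that of the coarse solution. Otherwise let $E_\nu$ be the coarse solution.

Call $\nu$ fine or coarse accordingly, and put $c_\nu=d_\pi(E_\nu)$. For each edge of $E_\nu$, take a path realizing its $d_\pi$-length whose inner points are endpoints of edges in $H_{\le\pi}$. Let $H_\nu$ consist of the edges of these paths outside $H_{\le\pi}$. Then $d(H_\nu)\le c_\nu$, and $H_{\le\nu}$ connects every edge of $E_{\le\nu}$.

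Fix a time $t$ at which $\nu$ is present, and write $f_\nu(j)=f(j;D_t\mid H_{\le\pi})$. Since $|D_t\triangle D_\nu|\le3\tau_s$, Lemma 4 gives
$$\text{fine cost}\le12f_\nu(\tau_s),\qquad\text{coarse cost}\le12f_\nu(107\tau_s),\tag{1}$$
and
$$\mathrm{def}(D_t\mid H_{\le\nu})\le\mathrm{def}(D_t\mid E_{\le\nu})\le\begin{cases}35\tau_s&\text{if $\nu$ is fine,}\\883\tau_s&\text{always.}\end{cases}\tag{2}$$
The last bound also holds at the root, since $n\le\tau_0$. Applying it to $\pi$ at the time of $\nu$'s snapshot gives
$$|E_\nu|\le1766\,M\tau_s.\tag{3}$$

**Lemma 7.** Let $\nu_a,\dots,\nu_b$ be a downward path of present nodes, where $\nu_s$ has depth $s$ and $a\ge1$. Then $\sum_{s=a}^bc_{\nu_s}\le3457\,f_{\nu_a}(\tau_b)$.

*Proof.* Write $c_s=c_{\nu_s}$, $f_s=f_{\nu_s}$ and $f^*=f_a(\tau_b)$. Let $\nu_{a-1}$ be the parent of $\nu_a$.

Take an edge set attaining $f^*$, weighted by $d$. Add a set $Z$ of at most $\tau_b$ further edges, of weight zero, so that the resulting set $Q$ together with $H_{\le\nu_{a-1}}$ connects $D_t$. We scan $s=a,\dots,b$, maintaining that $H_{\le\nu_s}\cup Q$ connects $D_t$.

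Suppose $\nu_s$ is fine. Apply Lemma 5 with $H=H_{\le\nu_{s-1}}$, $H'=H_{\le\nu_s}$ and $r=35\tau_s$, and replace $Q$ by $Q'$. Let $\sigma_s$ be the weight saved. The set $S\setminus Z$ shows that $f_s(106\tau_s)\le3\sigma_s$. By the rule and (1),
$$c_s\le48\cdot12\cdot3\,\sigma_s.$$
The savings sum to at most $f^*$, so the fine nodes cost at most $1728f^*$ in total.

Suppose $\nu_s$ is coarse. Leave $Q$ unchanged. By the rule and (1), $c_s\le f_s(\tau_s)/4$. If $s<b$, then (2) and $883\tau_{s+1}\le\tau_s$ show that
$$f_s(\tau_s)\le d(H_{\nu_s}\cup H_{\nu_{s+1}})\le c_s+c_{s+1}.$$
If $s=b$, then $f_s(\tau_s)\le f^*$.

Altogether, $\sum c_s\le1728f^*+\frac12\sum c_s+\frac14f^*$. ∎

**Lemma 8.** At every time $t$, the present nodes satisfy $\sum_\nu c_\nu=O(\mathrm{OPT}(D_t))$.

*Proof.* The nodes containing $t$ form a path $\nu_0,\nu_1,\dots,\nu_L$. By Lemma 7, they cost $O(\mathrm{OPT})$.

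Let $\nu_s^+$ be the next node of depth $s\ge1$. Its parent is $\nu_{s-1}$ or $\nu_{s-1}^+$. So these nodes split into downward paths with disjoint depth ranges $[a,b]$, each hanging from $\nu_{a-1}$.

If $b<L$, then (2) gives $f_{\nu_a^+}(\tau_b)\le c_{\nu_a}+\dots+c_{\nu_{b+1}}$. For the one path with $b=L$, we have $f_{\nu_a^+}(\tau_b)\le\mathrm{OPT}$. Each $c_{\nu_s}$ occurs at most twice in these bounds, so Lemma 7 gives $\sum_sc_{\nu_s^+}=O(\mathrm{OPT})$.

The preceding nodes are handled identically. ∎

### 2.3 Proof of Theorem 1

Switch on the edges of $E_\nu$ evenly during the $\tau_s$ steps before the interval $\nu$. Keep them on during $\nu$, and switch them off evenly during the next $\tau_s$ steps. Let $\hat E_\nu$ be the part that is currently on. By (3), each update switches $O(LM)$ edges.

Let $h=\lfloor\log_2L\rfloor+1$. For a node $\nu$ of depth $s\ge1$, let $\nu^\uparrow$ be the ancestor whose depth is $s$ with its lowest binary 1 cleared. At most $h$ such jumps lead to the root.

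Let $H^\nu$ be the union of the sets $H_\mu$ on the path from $\nu$ up to, but excluding, $\nu^\uparrow$. Then $d_\nu=d_{\nu^\uparrow}/H^\nu$. Let $\mathrm{Lift}_\nu$ be the map of Lemma 6 for $(\delta,H,\theta)=(d_{\nu^\uparrow},H^\nu,h)$. It is computed once.

Define multisets from the leaves upward:
$$G_\nu=\biguplus_{\mu\text{ child of }\nu}\hat E_\mu\ \uplus\biguplus_{\mu:\ \mu^\uparrow=\nu}\mathrm{Lift}_\mu(G_\mu).$$
They are empty at nodes that are not present.

Let $\nu_L$ be the leaf containing $t$. By (2), there is a set $B_t\subseteq D_t$ of at most 883 pairs such that $E_{\le\nu_L}\cup B_t$ connects $D_t$. Output
$$F_t=G_{\rm root}\cup B_t.$$

*Feasibility.* All edges of $E_{\le\nu_L}$ are on, and lifting preserves connections.

*Recourse.* Switching one edge changes at most $8^h=O(L^3)$ edges of $G_{\rm root}$. The set $B_t$ contributes $O(1)$ changes. The total is $O(L^4M)$ per update.

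*Cost.* Measure $G_\nu$ in $d_\nu$ and apply property 2 of Lemma 6 repeatedly. With sums over the present non-root nodes,
$$d(G_{\rm root})\le(1+1/h)^h\Big(\sum_\nu c_\nu+2(h+1)\sum_\nu d(H^\nu)\Big).$$
A given depth lies in the jump range of at most $h$ depths, one for each position of the lowest 1. Each depth has three present nodes. Hence $\sum_\nu d(H^\nu)\le3h\sum_\nu c_\nu$.

Lemma 8 now gives $d(G_{\rm root})=O(h^2)\,\mathrm{OPT}$. Also $d(B_t)\le883\,\mathrm{OPT}$. All computations involve only terminals of $D_t$ and of present snapshots, and take polynomial time. ∎

## 3. The lower bound

On the line, the optimal cost is the length of the union of the demand intervals. We present batches of longer and fewer intervals. Later batches allow too few changes to remove or link the many small components built earlier. The following game captures this.

### 3.1 A game on the unit interval

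Fix $K\ge0$ and a multiple $M$ of 4; this $M$ is unrelated to Section 2. Put $N_k=2^{k+2}-2$, $N=N_K$ and $\ell_j=M^{j-N}$. For $0\le j\le N$, a *level-$j$ cell* is an interval $[i\ell_j,(i+1)\ell_j)\subseteq[0,1)$. A cell of positive level has $M$ children.

Start with $g_0=0$. Round $j=1,\dots,N$ has two moves:

1. The adversary requests a union $A_j$ of level-$(j+1)$ cells, with $A_N=\emptyset$.
2. The player chooses $g_j:[0,1)\to\{0,1\}$, constant on level-$j$ cells and equal to 1 on $A_j$.

Let $V=\sum_j\int|g_j-g_{j-1}|$, and let $p$ be the measure of $\bigcup_jA_j$.

Both our adversaries are built from *blocks*. A $k$-block starting at time $t$ acts on a cell $C$ of level $t+N_k$ during rounds $t+1,\dots,t+N_k$.

- A 0-block requests $C$ in round $t+1$.
- A $(k+1)$-block has two consecutive phases of $N_k+1$ rounds each. In the phase starting at time $u$, it selects some children of every level-$(u+N_k+1)$ cell in $C$. On each selected child it runs a $k$-block starting at time $u$. The last round of the phase is idle.

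The adversary runs one $K$-block on $[0,1)$ starting at time 0. While a block runs, it is the only source of requests in its cell.

For a block on $C$, write $\langle\cdot\rangle$ for the average over $C$. Let $v$ be the sum of $\langle|g_j-g_{j-1}|\rangle$ over its rounds, and let $x_0=\langle g_t\rangle$.

If the block has phases, let $S_1,S_2\subseteq C$ be the selected sets. Let $t_1$ be the time at which the second phase starts, and let $x_1=\langle g_{t_1}\rangle$. Note that $g_{t_1}$ is constant on each cell whose children were candidates for $S_1$.

**Lemma 9.** An oblivious randomized adversary can ensure $p\le4/(K+4)$ and $\mathbb E V\ge1$.

*Proof.* Always select a uniformly random half of the children. The coins for a phase are drawn in its first round.

A $k$-block covers a fixed fraction $p_k$ of its cell, with $p_0=1$. Indeed, in a $(k+1)$-block the first phase covers a fraction $p_k/2$ of every level-$t_1$ cell. The second phase entirely covers a fraction $p_k/2$ of those cells. Thus $p_{k+1}=p_k-p_k^2/4$. This gives $1/p_{k+1}\ge1/p_k+1/4$, and so $p_K\le4/(K+4)$.

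We show by induction that $\mathbb Ev\ge1-x_0$, conditional on $g_t$ and on all coins drawn before the block's own. For a 0-block this holds because $g_{t+1}=1$ on $C$.

In a larger block, the sub-blocks of the two phases contribute at least $(1-x_0)/2$ and $(1-\mathbb Ex_1)/2$ in expectation. The set $C\setminus S_1$ contributes during the first phase at least
$$\mathbb E\langle(g_{t_1}-g_t)\mathbf 1_{C\setminus S_1}\rangle=(\mathbb Ex_1-x_0)/2.$$
These three terms sum to $1-x_0$. ∎

**Lemma 10.** Let $T_k=(k+1)^2/8100$. An adaptive adversary can ensure $V\ge1/16+T_Kp$.

*Proof.* A block does nothing if $x_0>1/16$. Otherwise, in each selection it takes the three quarters of the children in which earlier requests cover the largest fraction.

Let $P_j(\omega)$ be the fraction of the level-$j$ cell of $\omega$ that is covered by $A_1\cup\dots\cup A_j$. Put $\varphi(z)=z+z^2$ and $\Psi_j=\langle\varphi(P_j)\rangle$. Let $\Delta\Psi$ be the change in $\Psi$ over the block. We prove that every $k$-block satisfies
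$$v\ge\frac{1-x_0}{16}+T_k\,\Delta\Psi.\tag{4}$$
For the top block, $x_0=0$ and $\Delta\Psi=\varphi(p)\ge p$, so (4) proves the lemma.

If $x_0>1/16$, then $\Delta\Psi\le0$ by Jensen's inequality. At the end of the block, $g$ is constant on $C$. So $v\ge\min(x_0,1-x_0)\ge(1-x_0)/16$.

Assume now that $x_0\le1/16$. For a 0-block, (4) follows from $v\ge1-x_0$ and $\Delta\Psi\le2$.

For a $(k+1)$-block, sum (4) over its sub-blocks, weighted by relative length. Add the variation $W$ on $C\setminus S_1$ during the first phase. The result is a lower bound on $v$, which we estimate in two parts.

*Terms without $\Psi$.* We have $W\ge\max(0,x_1/4-x_0)\ge(x_1-4x_0)/16$. So these terms total at least
$$\frac{(3/4-x_0)+(3/4-x_1)+(x_1-4x_0)}{16}\ \ge\ \frac{1-x_0}{16}+\frac1{64}.$$

*Terms with $\Psi$.* Consider phase $i$, starting at time $u$, and let $u'=u+N_k$. On each unselected child, the average of $\varphi(P)$ does not increase. So the sub-blocks contribute at least $T_k(\Psi_{u'}-\Psi_u)$.

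Round $u'+1$ is idle. Hence $\Psi_{u'}-\Psi_{u'+1}$ is the average, over level-$(u'+1)$ cells $B\subseteq C$, of the variance of $P_{u'}$ on $B$.

Let $a_B$ be the fraction of $B$ newly covered in this phase. By the selection rule, the mean of $P_{u'}$ on the selected children exceeds its mean on the others by at least $4a_B/3$. So the variance is at least
$$\tfrac34\cdot\tfrac14\,(4a_B/3)^2=a_B^2/3.$$
Let $a_i$ be the fraction of $C$ newly covered in phase $i$. By convexity, the phase contributes at least $T_k(\Psi_{u'+1}-\Psi_u+a_i^2/3)$.

Put $a=a_1+a_2$. Combining the two parts and using the AM–GM inequality,
$$v\ \ge\ \frac{1-x_0}{16}+T_k\Delta\Psi+\frac{T_ka^2}{6}+\frac1{64}\ \ge\ \frac{1-x_0}{16}+T_k\Delta\Psi+\frac{a\sqrt{T_k}}{10}.$$
Jensen's inequality and $\varphi'\le3$ on $[0,1]$ give $\Delta\Psi\le3a$. Also $T_{k+1}-T_k\le\sqrt{T_k}/30$. This proves (4) for $k+1$. ∎

### 3.2 From edge sets to the game

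Identify a requested cell with the demand joining its endpoints. In this subsection, $F_j$ denotes a finite edge set on the real line that connects all demands of $A_j$.

Call an edge of $F_j$ *short* if its length is at most $\sqrt M\,\ell_{j+1}$, and *long* otherwise. Call a component of $F_j$ *big* if its diameter is at least $\ell_{j+1}$, and *small* otherwise. Let $Y_j$ be the union of the intervals spanned by short edges of big components.

Set $g_j=1$ on $A_j$ and on every level-$j$ cell contained in $Y_j$, and set $g_j=0$ elsewhere. This is a legal move, determined by $A_j$ and $F_j$.

**Lemma 11.** Let $m_j=\sum_{i=j}^{N-1}|F_i\triangle F_{i+1}|$. Then
$$V\le2d(F_N)+\frac{6N}{\sqrt M}\sum_{j=1}^N\big(d(F_j)+m_j\ell_{j+2}\big).$$

*Proof.* The set $F_j$ has at most $d(F_j)/\ell_{j+1}$ big components and at most $d(F_j)/(\sqrt M\ell_{j+1})$ long edges. Removing the long edges splits the big components into at most $2d(F_j)/\ell_{j+1}$ connected *pieces*. Each piece spans an interval. Up to finitely many points, $Y_j$ is the union of these intervals.

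For each $j$, declare the following points of $[0,1)$ exceptional.

1. **Points of $Y_j$ with $g_j=0$.** Each piece contributes at most $2\ell_j$, for a total measure of at most $4d(F_j)/M$.
2. **Points of $A_j\setminus Y_j$.** Suppose a requested cell $[x,y)$ is not contained in $Y_j$. Its endpoints lie in one big component. The piece containing $x$ has its right end in $[x,y)$, so it is incident to a long edge. Different cells give different pieces. The total measure is therefore at most $2d(F_j)/\sqrt M$.
3. **Points spanned by a short edge of $F_j$ that is missing from some later $F_i$.** Their measure is at most $m_j\ell_{j+2}/\sqrt M$.
4. **Points spanned by a small component of $F_j$ that is incident, in some later $F_i$, to an edge outside $F_j$.** Their measure is at most $2m_j\ell_{j+1}=2m_j\ell_{j+2}/M$.

At each point, $g$ switches at most $N$ times. So the exceptional points contribute at most the error term in the lemma.

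Let $\omega$ be any other point. Then $g_j(\omega)=1$ exactly when $\omega\in Y_j$. For each maximal run of ones in $g_1(\omega),\dots,g_N(\omega)$, choose a short edge $e$ that witnesses $\omega\in Y_j$ at the start of the run. By item 3, $e$ belongs to all later $F_i$, and it remains short.

If the run is followed by a zero, the component of $e$ is small in that round. By item 4, it stays small from then on. So different runs have different witnesses, all of which lie in $F_N$ and span $\omega$.

The number of switches at $\omega$ is thus at most twice the number of edges of $F_N$ spanning $\omega$. Integrating gives $2d(F_N)$. ∎

### 3.3 Proof of Theorem 2

Take $M=(600N^3R)^2$. Use the adversary of Lemma 10 against a deterministic algorithm, and that of Lemma 9 against a randomized one. In each model we produce a play in which $F_j$ is the algorithm's solution for the demands of $A_1,\dots,A_j$, and
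$$\mathbb E\,m_j\le2NR/\ell_{j+2}.\tag{5}$$
Round $j$ has at most $1/\ell_{j+1}=M^{N-j-1}$ demands.

**Insertions only, worst-case recourse.** Insert the demands round by round, and let $F_j$ be the solution after round $j$. At most $2/\ell_{j+2}$ insertions follow round $j$. This gives (5).

**Insertions and deletions, amortized recourse.** Run $\mathrm{Play}(1)$, where $\mathrm{Play}(j)$ does the following.

1. Choose $A_j$ by the adversary's strategy, given the moves currently recorded by the enclosing calls. Draw any coins for round $j$ afresh.
2. Insert the demands of $A_j$.
3. Repeat $M$ times: record the current solution as $F_j$, and, if $j<N$, call $\mathrm{Play}(j+1)$.
4. Delete the demands of $A_j$.

There are $M^{j-1}$ calls to $\mathrm{Play}(j)$, so there are at most $2NM^{N-2}$ updates in total.

Choose one of the $M$ repetitions uniformly and independently at each depth. This selects a legal play of the game. For the adversary of Lemma 9, the update sequence does not depend on the algorithm, and the coins of round $j$ are independent of $F_1,\dots,F_{j-1}$.

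All changes counted by $m_j$ occur within one call to $\mathrm{Play}(j+1)$, chosen uniformly from $M^j$ disjoint calls. Thus $\mathbb Em_j\le2NRM^{N-2}/M^j$, which is (5).

**Conclusion.** Let $\rho$ be the competitive ratio. We may assume $\rho\le N$, since otherwise the bounds below already hold. The optimum is always at most 1, and it equals $p$ when $F_N$ is recorded. Lemma 11 and (5) give
$$\mathbb EV\le2\rho\,\mathbb Ep+\frac{6N^2(\rho+2NR)}{\sqrt M}\le2\rho\,\mathbb Ep+0.03.$$
For a deterministic algorithm, Lemma 10 yields $\rho>(K+1)^2/16200$. For a randomized algorithm, Lemma 9 yields $\rho\ge(K+4)/9$.

Both sequences have at most $M^N=(600N^3R)^{2N}\le R^{O(N\log N)}$ updates. For large $q$, take the largest $K$ with $N\le\sqrt q$. Then $M^N\le R^q=n$ and $K\ge\frac12\log_2q-3$. For bounded $q$, the theorem follows from $\rho\ge1$. ∎

## 4. What remains open

Three cases are not settled here. For recourse below $\log^5n$, Theorem 2 applies, but Corollary 3 gives no matching algorithm. For randomized algorithms, the bounds are $\Omega(\log q)$ and $O(\log^2q)$. Under insertions only, it remains open whether the amortized recourse $O(\log n)$ of [13] can be made constant.
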